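\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb C}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbD}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\fA}{\mathfrak A}
\newcommand{\hO}{\hat\Omega}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Univ}{Univ}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

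\title{Finiteness theorems for unitary vertex operator algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Zhu's $C_2$-algebra of every simple unitary vertex operator algebra has polynomial growth, so that the associated variety is always finite-dimensional. When the central charge is less than $2$, we prove that the vertex operator algebra is strongly finitely generated. Neither result assumes rationality.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $V=\bigoplus_{n\ge0}V_n$ be a simple unitary vertex operator algebra (VOA), with vacuum $\Omega$, conformal vector $\nu$, central charge $c$, and vertex operators $Y(a,z)=\sum a_{(n)}z^{-n-1}$. Write $V_+=\bigoplus_{n>0}V_n$, and consider the subspaces
\[
C_2(V)=\Span\{a_{(-2)}b \mid a,b\in V\},\qquad
C_1(V)=C_2(V)+\Span\{a_{(-1)}b\mid a,b\in V_+\}.
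\]
The quotient $R_V=V/C_2(V)$ is a graded commutative algebra \cite{Zhu}, whose spectrum is the \emph{associated variety} of $V$. A set of homogeneous vectors of $V_+$ \emph{strongly generates} $V$ if the normally ordered products of their derivatives span $V$. This happens exactly when the set spans $V_+/C_1(V)$. Thus $V$ is strongly finitely generated if and only if $R_V$ is a finitely generated algebra \cite{Arakawa}.

It is an open problem whether this is always the case. A weaker question is whether the associated variety is at least finite-dimensional. Without unitarity both statements fail: at non-integral central charge, $\mathcal W_{1+\infty}$ is simple and freely generated by one field of each positive weight \cite{FKRW}. We answer the second question in general, and the first one for $c<2$.

\begin{thmalpha}\label{thm: A}
For every simple unitary VOA $V$ there is an integer $d$ such that
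\[
\dim (R_V)_{\le N}=O(N^d).
\]
In particular, the associated variety of $V$ is finite-dimensional, Zhu's algebra $A(V)$ has finite Gelfand--Kirillov dimension, and a minimal strong generating set has $O(N^d)$ elements of weight at most $N$.
\end{thmalpha}

\begin{thmalpha}\label{thm: B}
Every simple unitary VOA of central charge $c<2$ is strongly finitely generated.
\end{thmalpha}

These appear below as Theorems~\ref{thm: growth} and~\ref{thm: generation}. We do not settle strong finite generation for $c\ge2$; Remark~\ref{rem: limit} identifies the step which is missing.

Earlier finiteness results need additional hypotheses. For $c<1$, a unitary VOA is a finite extension of a minimal model, and the corresponding nets are classified in \cite{KL}. At $c=1$ there are classifications under spectral or rationality assumptions \cite{Carpi,Xu,GR}. For general $c$, Dong and Zhang \cite{DZ} obtained finite generation when the class of $\nu$ in $A(V)$ is algebraic. The recent preprint \cite{RC} shows that for unitary $V$ this hypothesis makes $R_V$ finite-dimensional, which is the case $d=0$ of Theorem~\ref{thm: A}. Beyond the rational setting, strong finite generation is known for particular constructions, such as orbifolds of free fields and generic cosets \cite{CL,LL}.

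Our proofs go by induction on $c$. If $R_V$ is infinite-dimensional, we rescale vectors orthogonal to $C_2(V)$ and obtain a ground state of non-zero energy density on the line. The dual net of this state contains a free boson. We then degenerate $V$ to the tensor product of that boson with a unitary VOA of central charge at most $c-1$. For the Virasoro net, realisations by a free boson go back to \cite{BSM} in this setting, and ground states and their dual nets were studied by Tanimoto \cite{Tanimoto}. The idea of obtaining free fields from a point of the associated variety appears in physics in \cite{BMR}. The analytic results we rely on are those of Wang--Yang and Henriques--Tener recalled in Theorems~\ref{thm: nets} and~\ref{thm: annuli}.

\section{Vertex operators on the line}

From now on, unitary VOAs are simple, and we follow the conventions of \cite{CKLW}. We write $\partial=L_{-1}$, $V_{\le h}=\bigoplus_{n\le h}V_n$, and $\Theta$ for the PCT involution. The space $V$ is spanned by derivatives of quasi-primary vectors, and a quasi-primary $a$ of weight $h$ satisfies
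\begin{equation}\label{eq: adjoint}
(a_{(-m)})^*=(-1)^h(\Theta a)_{(m+2h-2)}.
\end{equation}
For a graded vertex algebra $G$ and integers $h,D\ge1$, define the graded subspace
\[
Z_{h,D}(G)=\{v\in G\mid a_{(n)}v=0\text{ for all }a\in G_{\le h}\text{ and }n\ge D\}.
\]
Recall that $V$ is called \emph{$C_2$-cofinite} if $\dim R_V<\infty$.

\begin{lem}\label{lem: poles}
(i) We have $C_2(V)^\perp\subset Z_{h,2h}(V)$ for every $h$. The vectors of $C_2(V)^\perp$ are killed by $L_1$ and by all $L_n$ with $n\ge3$.

(ii) If $V$ is $C_2$-cofinite, there is an $h$ such that $\dim Z_{h,D}(V)<\infty$ for all $D$.
\end{lem}

\begin{proof}
The space $C_2(V)$ contains $\partial V$ and $a_{(-m)}V$ for all $m\ge2$. So (i) follows from \eqref{eq: adjoint} and the identity $(\partial a)_{(n)}=-na_{(n-1)}$.

For (ii), choose a homogeneous basis $X$ of $C_2(V)^\perp\cap V_+$, and choose $h$ with $X\subset V_{\le h}$. The elements of $X$ are quasi-primary. By \cite[Prop.~8]{GN}, $V$ is spanned by the vectors $a^1_{(-m_1)}\cdots a^r_{(-m_r)}\Omega$ with $a^i\in X$ and $m_1>\dots>m_r>0$. All but finitely many of them have $m_1\ge D$, and these are orthogonal to $Z_{h,D}(V)$ by \eqref{eq: adjoint}.
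\end{proof}

Let $H$ be the Hilbert space completion of $V$, and $H^\infty$ the space of smooth vectors for $L_0$. By a conformal net we mean an irreducible diffeomorphism covariant net on $S^1$.

\begin{thm}\label{thm: nets}
(i) \cite[Thm.~1.1]{WY} Every unitary VOA satisfies polynomial energy bounds, and its smeared vertex operators generate a conformal net.

(ii) \cite{HTa,HTc,HTd} Every conformal net arises in this way from a unitary VOA structure on its finite-energy vectors, with conformal vector $L_{-2}\Omega$. In particular, the eigenspaces of $L_0$ are finite-dimensional.
\end{thm}

Let $\cA$ be the net of $V$, and $U(\gamma)$ the unitary implementing a diffeomorphism $\gamma$. We identify the closed unit disc $\bbD$ with the closed upper half-plane, including $\infty$, by $C(x)=(1+ix)/(1-ix)$. Vertex operators are transported to $\bbR$ by setting $a(x)=C'(x)^hY(a,C(x))$ for $a$ quasi-primary of weight $h$, and $(\partial a)(x)=\partial_xa(x)$. This change of coordinate preserves operator product expansions.

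For $f\in C_c^\infty(\bbR)$, the operator $a(f)=\int a(x)f(x)dx$ preserves $H^\infty$. Its closure is affiliated with $\cA(I)$ if $f$ is supported in the open interval $I$. On $H^\infty$ we have
\begin{equation}\label{eq: commutator}
a(f)^*=(\Theta a)(\bar f),\qquad [a(f),b(g)]=2\pi i\sum_{n\ge0}\tfrac1{n!}\,(a_{(n)}b)(f^{(n)}g).
\end{equation}
Let $\cF(I)$ be the linear span of the $a(f)$ with $a\in V$ and $f$ supported in $I$. Put $T(f)=-\frac1{2\pi}\nu(f)$, so that $e^{isT(f)}$ implements the flow of the real vector field $f\partial_x$.

\begin{lem}\label{lem: fields}
(i) Let $a,b\in V$ and $\xi\in H^\infty$. For large $M$, the $H$-valued distribution $(x-y)^Ma(x)b(y)\xi$ and its derivatives can be restricted to the diagonal, and
\[
\tfrac1{k!}\,\partial_x^k\big[(x-y)^Ma(x)b(y)\xi\big]_{x=y}=(a_{(M-1-k)}b)(y)\xi .
\]

(ii) If $I$ is a bounded interval and $\gamma$ is a compactly supported diffeomorphism of $\bbR$, then $\cF(I)U(\gamma)\Omega$ is dense in $H$.
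\end{lem}

\begin{proof}
(i) We work on the circle. For large $M$, the two fields in $(z-w)^MY(a,z)Y(b,w)\xi$ may be written in either order. A mode lowering the weight by $n$ only sees the components of $\xi$ of weight at least $n$. So the energy bounds give a $p$ such that, for every $l$, the coefficient of $z^{-m}w^{-n}$ is bounded by
\[
(1+|m|+|n|)^p\max(1,m,n)^{-l}
\]
times a continuous seminorm of $\xi$. The coefficients therefore decay rapidly in a conic neighbourhood of the line $m+n=0$. Hence the restrictions exist, and are continuous in $\xi$. For $\xi\in V$ the formula is the operator product expansion.

(ii) For $a$ quasi-primary of weight $h$, \eqref{eq: commutator} shows that $i[T(g),a(f)]$ equals $a((h-1)g'f-gf')$ plus smeared fields of lower weight. Given $X_0\in\cF(I)$, we can thus solve $\frac d{ds}X_s=i[T(g),X_s]$ by a triangular system of transport equations, with $X_s\in\cF(\exp(sg\partial_x)I)$. Differentiating on $H^\infty$ gives $X_s=e^{isT(g)}X_0e^{-isT(g)}$. Since $\gamma$ is a product of flows, $U(\gamma)^*\cF(I)U(\gamma)=\cF(\gamma^{-1}I)$. Finally, $\cF(J)\Omega$ is dense for every interval $J$, because $Y(a,z)\Omega$ is holomorphic in the disc.
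\end{proof}

Let $\Univ$ be the semigroup of holomorphic embeddings $\bbD\to\bbD$ that are smooth up to the boundary. The image is allowed to meet $S^1$.

\begin{thm}[Henriques--Tener]\label{thm: annuli}
The unitary action of the M\"obius group on $H$ extends to an action $f\mapsto A_f$ of $\Univ$ by bounded operators, with the following properties.
\begin{enumerate}
\item[(i)] If $f$ fixes the centre of $\bbD$, then $A_f$ acts on $V$ by the usual change of coordinate operator, which has the form $\alpha^{L_0}\exp(\sum_{n\ge1}c_nL_n)$.
\item[(ii)] If $f(S^1)$ contains the complement of an interval $J$, then $A_fA_f^*\in\cA(J)$.
\item[(iii)] Suppose that $f_1,f_2\in\Univ$ have disjoint images, that $f_1(S^1)$ contains a neighbourhood of $\bar I$ in $S^1$, and that a diffeomorphism $\gamma$ agrees with $f_1$ near $f_1^{-1}(\bar I)$. Then there is a bounded operator $\mathsf Y:H\otimes H\to H$ such that
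\[
xA_{f_2}\eta=\mathsf Y\big(U(\gamma)^*xU(\gamma)\Omega\otimes\eta\big)\qquad(x\in\cA(I),\ \eta\in H).
\]
\end{enumerate}
\end{thm}

The action is constructed in \cite{HTb}; see \cite[\S4]{HTa} for (i). In (ii), the annulus of $f$ is the product of a bigon supported in $J$ and a diffeomorphism, and bigons act by local operators \cite[\S7]{HTb}. Part (iii) is \cite[Thm.~A]{HTc} for two discs, with $x$ inserted on the boundary of the first.

\section{Ground states}

In this section and the next, $V$ is not $C_2$-cofinite. Our aim here is to construct a positive energy representation on the line in which the energy density is a non-zero constant.

Let $\fA$ be the $C^*$-algebra generated by the $\cA(I)$ for bounded $I\subset\bbR$, let $\tau_s$ be the translations, and put $I_k=(-k,k)$. We call a positive functional $\omega$ on $\fA$ a \emph{ground functional} if it is translation invariant and if, for every local $x$, there is a measure $\mu$ on $[0,\infty)$ with $\omega(x^*\tau_s(x))=\int e^{ips}d\mu(p)$.

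For infinitely many $N$ we can choose a unit vector $v_N\in V_N\cap C_2(V)^\perp$. Let $\delta_R(z)=Rz$, and set
\[
w_N=U(\delta_{\sqrt N})v_N,\qquad \omega_N=\ip{w_N,\,\cdot\;w_N}.
\]

\begin{lem}\label{lem: preimage}
Let $f\in\Univ$ map an arc around $\infty$ into the boundary, with $f(z)=z+O(1/z)$ at $\infty$. Then for large $N$ we have $w_N=A_f\eta_N$, where $\|\eta_N\|$ is bounded.
\end{lem}

\begin{proof}
Put $R=\sqrt N$. For large $N$ we have $iR=f(z_R)$ with $z_R=iR+O(1/R)$. Let $m(z)=\re z_R+z\im z_R$. The map $g=\delta_R^{-1}\circ f\circ m\in\Univ$ fixes the centre $i$, and $g(z)=z+O(1/N)$ uniformly near $i$. By Theorem~\ref{thm: annuli}(i), $A_g$ is invertible on $V$, with inverse $\alpha^{L_0}\exp(\sum c_nL_n)$, where $\alpha=1+O(1/N)$ and $c_2=O(1/N)$.

By Lemma~\ref{lem: poles} and the Virasoro relations, $L_1$ and all $L_n$ with $n\ge3$ vanish on $\bbC[L_2]v_N$. Hence $v_N=A_g\,\alpha^{L_0}e^{c_2L_2}v_N$. The norm of $L_2$ on $V_{\le N}$ is $O(N)$, so we may take $\eta_N=U(m)\alpha^{L_0}e^{c_2L_2}v_N$.
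\end{proof}

\begin{lem}\label{lem: domination}
For every $k$ there are a unit vector $\xi_k\in H^\infty$ and a $[0,\infty]$-valued function $\Lambda_k$ on the positive functionals of $\fA$ with the following properties. The spaces $\cF(I_k)\xi_k$ and $\cA(I_k)\xi_k$ are dense. The function $\Lambda_k$ is additive, positively homogeneous and weak-$*$ lower semicontinuous. Moreover $\limsup_N\Lambda_k(\omega_N)<\infty$, and
\begin{equation}\label{eq: domination}
\omega(x^*x)\le\Lambda_k(\omega)\,\|x\xi_k\|^2\qquad(x\in\cA(I_k)).
\end{equation}
\end{lem}

\begin{proof}
Choose $f_1,f_2,\gamma$ as in Theorem~\ref{thm: annuli}(iii) for $I=I_k$. We arrange that $\gamma$ is compactly supported in $\bbR$ and that the image of $f_2$ contains a neighbourhood of $\infty$. By Schwarz reflection, we may reparametrise $f_2$ so that Lemma~\ref{lem: preimage} applies. Put $\xi_k=U(\gamma)\Omega$ and $b=\|\mathsf Y\|^{-2}A_{f_2}A_{f_2}^*$. The density statements follow from Lemma~\ref{lem: fields}(ii) and the Reeh--Schlieder theorem.

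By Theorem~\ref{thm: annuli}, we have $b\in\fA$ and $\|xb^{1/2}\|\le\|x\xi_k\|$ for $x\in\cA(I_k)$. Define
\[
\Lambda_k(\omega)=\lim_{\varepsilon\searrow0}\,\omega\big((b+\varepsilon)^{-1}\big),
\]
an increasing limit of continuous linear functions. The inequality
\[
x^*x\le\|x(b+\varepsilon)^{1/2}\|^2\,(b+\varepsilon)^{-1}
\]
gives \eqref{eq: domination}. From $w_N=A_{f_2}\eta_N$ we get $\Lambda_k(\omega_N)\le\|\mathsf Y\|^2\|\eta_N\|^2$.
\end{proof}

Let $(\pi,\Omega_\omega)$ be the GNS representation of $\omega$. If $\Lambda_k(\omega)<\infty$, then
\begin{equation}\label{eq: intertwiner}
S_k:x\xi_k\mapsto\pi(x)\Omega_\omega\qquad(x\in\cA(I_k))
\end{equation}
extends to an $\cA(I_k)$-linear map on $H$ of norm at most $\Lambda_k(\omega)^{1/2}$. If this holds for all $k$, the ranges of the $S_k$ have dense span, so $\pi$ is normal on each $\cA(I)$. When $\pi$ is locally normal, it extends to closed affiliated operators, and $S_k$ intertwines those as well.

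For real $f$ supported in $I_k$, define $\omega(T(f))$ as the limit of $\omega$ on spectral truncations of $T(f)$. By \eqref{eq: domination}, this limit is uniform on each set $\{\Lambda_k\le\mathrm{const}\}$. So it is weak-$*$ continuous there.

\begin{lem}\label{lem: limit}
A subsequence of $(\omega_N)$ converges to a ground state $\omega$ with $\Lambda_k(\omega)<\infty$ for all $k$ and $\omega(T(f))=\frac2\pi\int f$.
\end{lem}

\begin{proof}
Since $H$ is separable, \eqref{eq: domination} and a diagonal argument give a convergent subsequence. Its limit has all $\Lambda_k$ finite, and
\[
\omega_N(T(f))=\frac2\pi\int\frac{f(x)\,dx}{(1+x^2/N)^2}\;\longrightarrow\;\frac2\pi\int f.
\]

Let $K_N=\frac2{\sqrt N}\,U(\delta_{\sqrt N})(L_0-N)U(\delta_{\sqrt N})^*$. It kills $w_N$ and implements the flow of $(1+x^2/N)\partial_x$. For fixed $s$ and local $y$, the operators $e^{isK_N}ye^{-isK_N}$ eventually lie in one $\cA(I_k)$ and converge strongly to $\tau_s(y)$. It follows from \eqref{eq: domination} that $\omega$ is translation invariant, and that
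\[
\ip{yw_N,e^{isK_N}yw_N}\to\omega(y^*\tau_s(y)).
\]
The limit is continuous in $s$. So the spectral measures of $K_N$ in the vectors $yw_N$ converge weakly, by L\'evy's theorem.

Let $y\in\cA(I_k)$, and let $X\in\cF(I_k)$ involve fields of weight at most $h$. By Lemma~\ref{lem: poles}(i), these fields lower the weight of $v_N$ by at most $h$. Hence $Xw_N$ has $K_N$-spectrum in $[-2h/\sqrt N,\infty)$. On the other hand,
\[
\|(y-X)w_N\|\le\Lambda_k(\omega_N)^{1/2}\|(y-X)\xi_k\|,
\]
and the last factor can be made arbitrarily small. So the limit measure is supported in $[0,\infty)$.
\end{proof}

The main result of this section is obtained by passing to a pure state.

\begin{prop}\label{prop: ground}
There are a locally normal representation $\pi$ of $\fA$ on a Hilbert space $\hat H$, a unit vector $\hO$, and a self-adjoint operator $P\ge0$, such that:
\begin{enumerate}
\item[(i)] $e^{isP}$ implements $\tau_s$, and $\ker P=\bbC\hO$.
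\item[(ii)] There are bounded maps $S_k:H\to\hat H$ with $S_k\xi_k=\hO$, which intertwine $\cA(I_k)$ and the closed operators affiliated with it.
\item[(iii)] The span $\cD$ of the vectors $\pi(a(f))\hO$ is dense, and $\hO$ is cyclic for every $\pi(\cA(I))$.
\item[(iv)] $\ip{\hO,\pi(T(f))\hO}=t\int f$ for a real number $t\ne0$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $\varepsilon_k>0$ so that $\Lambda=\sum\varepsilon_k\Lambda_k$ is at most $1$ on the state of Lemma~\ref{lem: limit}. Let $\cG$ be the convex set of ground functionals with $\Lambda\le1$. By \eqref{eq: domination}, $\cG$ is bounded, and the functions $s\mapsto\omega(x^*\tau_s(x))$ are equicontinuous as $\omega$ ranges over $\cG$. Hence $\cG$ is weak-$*$ compact. By the Krein--Milman theorem, it has an extreme point $\omega$ with $\omega(T(f))\ne0$ for some $f$.

In the GNS representation of a ground functional, the translation unitaries belong to $\pi(\fA)''$ \cite[Cor.~3.2.60]{BR}. So every positive functional dominated by $\omega$ is again a ground functional. As $\Lambda$ is additive, extremality implies that $\omega$ is a multiple of a pure state. We take the GNS representation of that state.

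By locality and irreducibility, every weak cluster point of $\pi(\tau_s(x))$ as $s\to\infty$ is a scalar, which gives (i). Part (ii) is \eqref{eq: intertwiner}, and (iv) follows from translation invariance. The space $\cD$ contains each $S_k\cF(I_k)\xi_k$, so it is dense. Finally, a vector orthogonal to $\pi(\cA(I))\hO$ is orthogonal to $\pi(a(f))\hO$ for $f$ supported in $I$. Since $P\ge0$, this extends to all $f$, so the vector is zero.
\end{proof}

\section{The dual net}

We keep the notation of Proposition~\ref{prop: ground}. The purpose of this section is to show that $\hat H$ is the completion of a unitary VOA, and that $V$ embeds in it.

Let $\cM(x)$ be the von Neumann algebra generated by the $\pi(\cA(I))$ with $I\subset(x,\infty)$. The vector $\hO$ is cyclic and separating for $\cM(0)$, and cyclic for $\cM(0)\cap\cM(1)'$. By \cite[Cor.~1.9]{GLW}, which rests on theorems of Borchers and Wiesbrock, there is a M\"obius covariant net $\cB$ on $\hat H$ with vacuum $\hO$ and translations $e^{isP}$, such that
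\[
\cB(x,y)=\cM(x)\cap\cM(y)'\supset\pi(\cA(x,y)).
\]
It is irreducible by Proposition~\ref{prop: ground}(i). We write $\hat U$ for its M\"obius representation and $\hat L_0,\hat L_{\pm1}$ for the generators.

For $n\ge1$, let $K_n=\ker(\hat L_0-n)\cap\ker\hat L_1$. For $k\in K_n$ and $\im z>0$, put $k[z]=C'(z)^ne^{C(z)\hat L_{-1}}k$. These vectors span a dense subspace of $\hO^\perp$, and
\begin{equation}\label{eq: two point}
\ip{k'[w],k[z]}=(-1)^n\ip{k',k}\,(z-\bar w)^{-2n}\qquad(k,k'\in K_n).
\end{equation}
The differential $k[z]dz^n$ is M\"obius covariant. Its boundary value can be paired with any smooth $(1-n)$-differential $f$ on $S^1$, giving a vector $k[f]$. By the Bisognano--Wichmann property, $K_n$ has a real form $K_n^\bbR$ such that
\begin{equation}\label{eq: real form}
k[f]\in\overline{\cB(I)_{sa}\hO}\qquad\text{for $k\in K_n^\bbR$ and real $f$ supported in $I$;}
\end{equation}
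see \cite{FJ} or \cite[\S9 and App.~B]{CKLW}.

For $a\in V$, write $\pi(a(f))\hO=\chi(a)(\int f)\,\hO+\Phi_a(f)$ with $\Phi_a(f)\perp\hO$. Suppose that $a=\Theta a\in V_h$. Translation covariance and Proposition~\ref{prop: ground}(i) give $\|\Phi_a(f)\|^2=\int|\hat f|^2d\mu$ for a measure $\mu$ on $(0,\infty)$, where $\hat f(p)=\int f(x)e^{ipx}dx$. The expectation value of the commutator \eqref{eq: commutator} shows that the odd part of $\mu$ has a polynomial density. Therefore
\begin{equation}\label{eq: density}
\|\Phi_a(f)\|^2=\int_0^\infty|\hat f(p)|^2q_a(p)\,dp,\qquad q_a\text{ a polynomial of degree at most }2h-1.
\end{equation}

\begin{lem}\label{lem: decomposition}
For $a=\Theta a\in V_h$, there are vectors $k_{n,i}\in K_n^\bbR$ such that
\[
\Phi_a(x)=\sum_{n\ge1,\;i\ge0,\;n+i\le h}\partial_x^i\,k_{n,i}[x].
\]
\end{lem}

\begin{proof}
By \eqref{eq: density}, $\Phi_a$ is the boundary value of a holomorphic function on the upper half-plane, whose norm is $O((\im w)^{-h})$ for $\im w\le1$. Fix $k\in K_n^\bbR$. By translation covariance, $\ip{\Phi_a(w),k[z]}=g(z-\bar w)$ for a holomorphic function $g$, and
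\[
|g(z)|\le \mathrm{const}\cdot\|k\|\,(\im z)^{-h-n}\qquad(0<\im z\le1).
\]

Let $f$ be real and supported in $I$. Then $\ip{\Phi_a(f),y\hO}$ is real for all self-adjoint $y\in\cB(I')$. By \eqref{eq: real form}, the differential $(f*g)(z)dz^n$ has real boundary values on $I'$. So it extends holomorphically across $I'$, and in particular $(f*g)(z)=O(z^{-2n})$ at $\infty$.

As $I$ is arbitrary, $g$ extends by reflection to $\bbC\setminus\{0\}$. The bound above shows that it has a pole of order at most $h+n$ at $0$. The decay of the functions $f*g$ then forces
\[
g(z)=\sum_{l=2n}^{h+n}c_l(k)z^{-l},
\]
where the $c_l$ are bounded real-linear functionals $K_n^\bbR\to\bbR$. By \eqref{eq: two point}, we can choose $k_{n,i}\in K_n^\bbR$ so that both sides of the claimed identity have the same inner product with every $k[z]$.
\end{proof}

Write $T_\pi(f)=\pi(T(f))$, which is self-adjoint for real $f$. We next bound it by $P$, adapting the argument of Fewster and Hollands \cite{FH}.

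\begin{lem}\label{lem: energy bound}
For real $f\in C_c^\infty(\bbR)$, the operator $T_\pi(f)(1+P)^{-1}$ is everywhere defined and bounded, and it depends continuously on $f$.
\end{lem}

\begin{proof}
Let $g\in C_c^\infty(\bbR)$ be real with $|g|\le\frac12$, and put $\kappa=\int\big((1-g)^{-1}-1\big)$. Fix a real $\rho\in C_c^\infty(1,2)$ with $\int\rho=1$. For large $R$, the equation
\[
\gamma'(x)=(1-g(x))^{-1}-\kappa R^{-1}\rho(x/R)
\]
defines a compactly supported diffeomorphism. We have $1/\gamma'=1-g+g_R$, where $g_R$ is supported in $[R,2R]$. As $R\to\infty$, $\int g_R\to\kappa$, while $g_R$ and its derivatives tend to $0$ in $L^2$.

Let $u=U(\gamma)$, and let $P_0$ be the generator of translations on $H$. The transformation law of the stress-energy tensor \cite{FH} gives, on $H^\infty$,
\[
u^*P_0u=P_0+T(g_R-g)+\sigma_R,\qquad\sigma_R=\frac c{12\pi}\int\Big(\partial_x\sqrt{1-g+g_R}\Big)^2.
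\]
The numbers $\sigma_R$ are bounded.

Let $\psi\in\cD$, so that $\psi\in S_kH^\infty$ for large $k$. We have $\pi(u)^*e^{isP}\pi(u)\psi=\pi(u^*\tau_s(u))e^{isP}\psi$. On $H^\infty$, the derivative of $u^*\tau_s(u)$ at $s=0$ is $i(u^*P_0u-P_0)$. Applying $S_k$, we find that $\pi(u)\psi$ is in the domain of $P$, and that
\[
0\le\ip{\pi(u)\psi,P\pi(u)\psi}=\ip{\psi,\big(P-T_\pi(g)+T_\pi(g_R)+\sigma_R\big)\psi}.
\]
By \eqref{eq: density}, $T_\pi(g_R)\hO\to\kappa t\,\hO$. So locality gives $\ip{\psi,T_\pi(g_R)\psi}\to\kappa t\|\psi\|^2$, and we conclude that $T_\pi(g)\le P+\mathrm{const}$ on $\cD$.

It follows that $\pm T_\pi(f)\le C_f(1+P)$ on $\cD$ for every real $f$. The same holds for the form $i[P,T_\pi(f)]=-T_\pi(f')$. The space $\cD$ is dense, translation invariant and consists of smooth vectors for $P$, so it is a core for every power of $P$. Nelson's commutator theorem \cite[Thm.~X.36$'$]{RS} now gives the operator bound. Continuity in $f$ follows from the closed graph theorem.
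\end{proof}

By Lemma~\ref{lem: decomposition}, there are $k_1,k_2\in K_1^\bbR$ and $k_3\in K_2^\bbR$ with
\begin{equation}\label{eq: stress}
T_\pi(f)\hO=t\big(\textstyle\int f\big)\hO+k_1[f]+k_2[f']+k_3[f].
\end{equation}

\begin{prop}\label{prop: conformal}
The net $\cB$ is a conformal net, whose stress-energy tensor $\hat T$ satisfies $\hat T(f)\hO=k_3[f]$.
\end{prop}

\begin{proof}
Let $\cE$ be the real vector space of symmetric operators with domain $D(\hat L_0)$. They are bounded for the graph norm. Say that $X\in\cE$ \emph{commutes weakly} with a bounded operator $y$ if $\ip{X\psi,y\psi'}=\ip{\psi,yX\psi'}$ for all $\psi,\psi'\in D(\hat L_0)$. Taking $\psi'=\hO$ gives:
\begin{itemize}
\item[$(*)$] If $X\hO=0$ and $X$ commutes weakly with an algebra for which $\hO$ is cyclic, then $X=0$.
\end{itemize}
Let $\cE(I)$ consist of the elements commuting weakly with $\cB(I')$. Since $D(\hat L_0)\subset D(P)$, Lemma~\ref{lem: energy bound} shows that $T_\pi(f)\in\cE(I)$ for real $f$ supported in a bounded interval $I$.

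Let $m$ be a M\"obius transformation with no pole in $\bar I$, and let $m_*f$ be the pushforward of the vector field $f$. Then $\hat U(m)^*T_\pi(m_*f)\hat U(m)$ belongs to $\cE(I)$. Up to a multiple of $\hO$, it sends $\hO$ to
\[
k_1[m'f]+k_2[f'+fm''/m']+k_3[f].
\]
Comparing $m(x)=x$ with $m(x)=2x$ shows that $k_1[f]\in\cE(I)\hO$. Taking next an $m$ that is not affine gives $k_2[f]\in\cE(I)\hO$, and then $k_3[f]\in\cE(I)\hO$. Let $J_1(f),J_2(f),\hat T(f)\in\cE(I)$ be the operators producing these three vectors. They are continuous in $f$. By $(*)$ they are unique, hence linear in $f$ and M\"obius covariant. Using covariance and partitions of unity, we extend $J_1,J_2$ to all real smooth functions on $S^1$, and $\hat T$ to all real smooth vector fields.

Rotation covariance shows that $\hat T(f)$ preserves the smooth vectors of $\hat L_0$, and that $i[\hat L_0,\hat T(f)]$ is an operator of the same kind. By Nelson's theorem, $\hat T(f)$ is essentially self-adjoint. Weak commutation and Haag duality then imply that its closure is affiliated with $\cB(I)$ when $f$ is supported in $I$. Thus $\hat T$ is a local M\"obius covariant field of dimension $2$.

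We claim that $\hat T(\partial_x)=P$. Let $X=J_1(1)+\hat T(\partial_x)-P$. Then $X\hO=0$, because $k_1[1]=k_3[\partial_x]=0$. Choose $f\in C_c^\infty(\bbR)$ equal to $1$ near $\bar I$. The operators $T_\pi(f)$ and $P$ induce the same flow on $\pi(\cA(I))$ for small times, so their difference commutes weakly with that algebra. By \eqref{eq: stress} and $(*)$, we have $X-(T_\pi(f)-P)\in\cE(I')$. So $X$ commutes weakly with $\pi(\cA(I))$, and $X=0$ by $(*)$. Dilations fix $J_1(1)$ and rescale $\hat T(\partial_x)-P$, so both vanish. This proves the claim.

By covariance, $\hat T$ produces all the M\"obius generators. The L\"uscher--Mack theorem (see \cite{FST}) says that such a field satisfies the Virasoro relations on the subspace it generates from $\hO$. They then hold on all smooth vectors, by the argument for $(*)$. This representation of the Virasoro algebra integrates to $\mathrm{Diff}(S^1)$ \cite{GW}, and diffeomorphisms supported in $I$ act by elements of $\cB(I)$. Hence $\cB$ is diffeomorphism covariant \cite[Prop.~3.7]{Carpi}.
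\end{proof}

We can now state the conclusion of the analytic part of the argument.

\begin{thm}\label{thm: embedding}
If $V$ is not $C_2$-cofinite, there are a unitary VOA $\hat V$ of central charge $\hat c\le c$ and an injective homomorphism of vertex algebras $\varphi:V\to\hat V$ with the following properties. The map $\varphi$ commutes with $\Theta$, it sends $V_{\le h}$ into $\hat V_{\le h}$, and
\[
\varphi(\nu)\in\bbC\hO+j+\hat V_2
\]
for a non-zero $j=\Theta j\in\hat V_1$ with $j_{(0)}\varphi(V)=0$.
\end{thm}

\begin{proof}
Let $\hat V$ be the VOA of $\cB$, given by Theorem~\ref{thm: nets}(ii). Then $k[f]=k(f)\hO$ for $k\in K_n$. The $\Theta$-fixed vectors of $K_n$ satisfy \eqref{eq: real form}, which determines the real form, so they make up $K_n^\bbR$. By Lemma~\ref{lem: decomposition}, there is a unique linear map $\varphi:V\to\hat V$ with
\[
\pi(a(f))\hO=\varphi(a)(f)\hO.
\]
It commutes with $\Theta$, preserves the vacuum, and does not increase weights.

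Let $f,g$ be supported in $I_k$, and let $y\in\cB(I_k')$. Then
\begin{align*}
\ip{y\hO,\pi(a(f))\pi(b(g))\hO}&=\ip{y\,\pi((\Theta a)(\bar f))\hO,\pi(b(g))\hO}\\
&=\ip{y\,\varphi(\Theta a)(\bar f)\hO,\varphi(b)(g)\hO}
=\ip{y\hO,\varphi(a)(f)\varphi(b)(g)\hO}.
\end{align*}
Hence $S_k\,a(f)b(g)\xi_k=\varphi(a)(f)\varphi(b)(g)\hO$. Applying Lemma~\ref{lem: fields}(i) to both sides gives $\varphi(a_{(n)}b)=\varphi(a)_{(n)}\varphi(b)$ for all $n$. As $V$ is simple, $\varphi$ is injective.

By \eqref{eq: stress} and Proposition~\ref{prop: conformal},
\[
\varphi(\nu)=-2\pi t\,\hO+j+\partial j'+\hat\nu,
\]
where $j,j'\in\hat V_1$ are $\Theta$-fixed and $\hat\nu$ is the conformal vector of $\hat V$. The relation $\nu_{(1)}\nu=2\nu$ gives $j_{(1)}j=-4\pi t\,\hO$, so $j\ne0$. The relation $\nu_{(3)}\nu=\frac c2\Omega$ gives $c=\hat c+12\|j'\|^2$. Finally, $\varphi(\nu)_{(0)}=j_{(0)}+\partial$ must agree with $\partial$ on $\varphi(V)$.
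\end{proof}

\section{Degenerations of vertex subalgebras}

The subalgebra $\varphi(V)$ is not graded. In this section we degenerate it to a unitary VOA, while keeping track of the spaces $Z_{h,D}$.

Let $\hat V$ be any unitary VOA. For $0\ne x\in\hat V$, let $\ini(x)$ be its non-zero homogeneous component of \emph{lowest} weight. For a subspace $X$, let $\ini(X)$ be the span of the $\ini(x)$ with $0\neq x\in X$. If $X$ is finite-dimensional, then $\dim\ini(X)=\dim X$. The product $\ini(x)_{(n)}\ini(y)$ is either zero or equal to $\ini(x_{(n)}y)$, and it vanishes if $x_{(n)}y=0$. In particular, if $X$ is a vertex subalgebra then $\ini(X)$ is a graded vertex subalgebra.

\begin{lem}\label{lem: semicontinuity}
Let $G$ be a graded vertex algebra, and let $\psi:G\to\hat V$ be an injective linear map onto a vertex subalgebra, with $\psi(G_{\le n})\subset\hat V_{\le n}$ for all $n$. Suppose that for homogeneous $a$, the order of the pole of $Y(\psi a,z)\psi v$ is at most that of $Y(a,z)v$. Put $G'=\ini(\psi G)$. If $G'_{\le h'}\subset\ini(\psi G_{\le h})$, then
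\[
\ini\big(\psi Z_{h,D}(G)\big)\subset Z_{h',D}(G')\quad\text{and}\quad\dim Z_{h,D}(G)_{\le N}\le\dim Z_{h',D}(G')_{\le N}
\]
for all $D$ and $N$. Given $h'$, the hypothesis holds for all large $h$.
\end{lem}

\begin{proof}
If $v\in Z_{h,D}(G)$, $a\in G_{\le h}$ and $n\ge D$, then $(\psi a)_{(n)}\psi v=0$. Hence $\ini(\psi a)_{(n)}\ini(\psi v)=0$, which gives the inclusion. For the inequality, apply it to $Z_{h,D}(G)_{\le N}$, whose image lies in $\hat V_{\le N}$. The last assertion holds because $G'_{\le h'}$ is finite-dimensional.
\end{proof}

For $j\in G_1$, let $Z^j_{h,D}(G)$ be the subspace of $Z_{h,D}(G)$ killed by all $j_{(n)}$ with $n\ge0$. If $G\subset\hat V$ and $\psi j=j$, the lemma holds for $Z^j$ with the same proof.

\begin{prop}\label{prop: degeneration}
Let $G\subset\hat V$ be a $\Theta$-stable graded vertex subalgebra, and let $0\ne j=\Theta j\in G_1$ satisfy $j_{(0)}G=0$. Then there is a unitary VOA $B$ of central charge at most $\hat c-1$ with the following property. For every $h'$ there is an $h$ such that, for all $D$ and $N$,
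\begin{align}
\dim Z_{h,D}(G)_{\le N}&\le(N+1)^{D-1}\dim Z_{h',D}(B)_{\le N},\label{eq: first bound}\\
\dim Z^j_{h,D}(G)_{\le N}&\le\dim Z_{h',D}(B)_{\le N}.\label{eq: second bound}
\end{align}
\end{prop}

\begin{proof}
The difficulty is that $G$ need not be stable under $L_1$. We use Zhu's change of coordinate \cite[Thm.~4.2.2]{Zhu}. This is an operator $\psi=\exp(\sum_{n\ge1}r_n\hat L_n)$ on $\hat V$, with $r_n\in\bbR$ and $r_1\ne0$, such that
\[
Y(\psi a,z)\psi v=\psi\,Y(e^{z\hat L_0}a,e^z-1)v.
\]
The formula shows that $\psi$ satisfies the hypotheses of Lemma~\ref{lem: semicontinuity} on every graded vertex subalgebra. Define
\[
G^0=G,\qquad G^{k+1}=\ini(\psi G^k).
\]
The operator $\psi$ fixes $j$ and commutes with $\Theta$ and $j_{(0)}$. So each $G^k$ is a $\Theta$-stable graded vertex subalgebra that contains $j$ and is killed by $j_{(0)}$.

Fix $n$. For each $m$, the numbers $\dim G^k_{\le m}$ are non-decreasing in $k$ and bounded by $\dim\hat V_{\le m}$. Take $k$ so large that they have stabilised for all $m\le n$, and put $X_m=\psi G^k_{\le m}$. For $m\le n$, comparing dimensions gives $\ini(X_m)=G^{k+1}_{\le m}$. An element of $X_m$ whose lowest component has weight $m$ is homogeneous. Hence $X_m$ contains $G^{k+1}_m$, and so $X_n=G^{k+1}_{\le n}$ is graded.

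Since $\psi-1$ lowers weights, taking top components shows that $X_n=G^k_{\le n}$. Thus $G^{k+1}_{\le n}=G^k_{\le n}$, and this space is stable under $\psi$. It is then stable under $\hat L_1$, because $r_1\hat L_1$ is the part of $\psi$ that lowers the weight by one.

The $G^k$ therefore converge, weight by weight, to a graded vertex subalgebra $W$ that is stable under $\Theta$ and $\hat L_1$. By \cite[Props.~5.23 and~5.29]{CKLW}, $W$ is a unitary VOA of central charge at most $\hat c$. It contains the Heisenberg field $j$, and $j_{(0)}W=0$. Hence
\[
W=\bbC[j_{(-1)},j_{(-2)},\dots]\otimes B,
\]
where the commutant $B$ of $j$ is a unitary VOA of central charge at most $\hat c-1$. We have
\[
Z_{h',D}(W)\subset\bbC[j_{(-1)},\dots,j_{(-D+1)}]\otimes Z_{h',D}(B),\qquad Z^j_{h',D}(W)\subset Z_{h',D}(B).
\]

Finally, choose $k_0$ such that $G^k_{\le h'}=W_{\le h'}$ is stable under $\psi$ for all $k\ge k_0$. Applying Lemma~\ref{lem: semicontinuity} $k_0$ times gives an $h$ with $\dim Z_{h,D}(G)_{\le N}\le\dim Z_{h',D}(G^{k_0})_{\le N}$. From $k_0$ on, the lemma applies with $h'$ on both sides. So $\dim Z_{h',D}(G^k)_{\le N}$ is non-decreasing in $k$, and for large $k$ it equals $\dim Z_{h',D}(W)_{\le N}$. This proves \eqref{eq: first bound}. The same steps for $Z^j$ prove \eqref{eq: second bound}.
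\end{proof}

\section{Polynomial growth and strong generation}

Suppose that $V$ is not $C_2$-cofinite, and take $\varphi$ and $j$ from Theorem~\ref{thm: embedding}. The graded subalgebra $G=\ini(\varphi V)$ is $\Theta$-stable, contains $j$, and is killed by $j_{(0)}$. We call the VOA $B$ which Proposition~\ref{prop: degeneration} attaches to $G$ a \emph{residual algebra} of $V$. Its central charge lies in $[0,c-1]$.

\begin{thm}\label{thm: growth}
For every unitary VOA $V$ there is an $h$ such that, for each $D$, the function $N\mapsto\dim Z_{h,D}(V)_{\le N}$ is bounded by a polynomial. Consequently, Theorem~\ref{thm: A} holds.
\end{thm}

\begin{proof}
We argue by induction on $\lfloor c\rfloor$. If $V$ is $C_2$-cofinite, the statement is Lemma~\ref{lem: poles}(ii). Otherwise $V$ has a residual algebra $B$, so $c\ge1$ and the statement holds for $B$. It passes to $G$ by \eqref{eq: first bound}, and then to $V$ by Lemma~\ref{lem: semicontinuity} applied to $\varphi$.

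By Lemma~\ref{lem: poles}(i), we have $\dim(R_V)_{\le N}\le\dim Z_{h,2h}(V)_{\le N}=O(N^d)$ for some $d$. Any $d+1$ elements of $R_V$ are then algebraically dependent, so $R_V$ has Krull dimension at most $d$. The associated graded algebra of $A(V)$ is a quotient of $R_V$, and $V_+/C_1(V)$ is a subquotient. This gives the remaining assertions.
\end{proof}

In particular, only polynomially many independent vectors of weight at most $N$ are killed by all the weight-lowering modes of $V_{\le h}$.

For strong generation, we exhibit the generators of $V$ as torsion elements of a finitely generated module.

\begin{prop}\label{prop: criterion}
If $V$ has a $C_2$-cofinite residual algebra, then $V$ is strongly finitely generated.
\end{prop}

\begin{proof}
Let $Q=\bigoplus_{n\ge3}\big(V_n\cap C_1(V)^\perp\big)$. We must show that $\dim Q<\infty$. The vectors of $Q$ are killed by $L_n$ for all $n\ge1$. For $n=2$ this is orthogonality to $\nu_{(-1)}V_+$, and otherwise it is Lemma~\ref{lem: poles}(i).

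Let $Q^m=\{w\in Q\mid\varphi(w)\in\bigoplus_{n\ge m}\hat V_n\}$, and let $E=\ini(\varphi Q)$, so that $Q^m/Q^{m+1}\cong E_m$. Since $\nu_{(n)}Q=0$ for $n\ge2$, the operators $j_{(n)}$ with $n\ge2$ vanish on $E$. So does $j_{(0)}$. The operator $L_0=\nu_{(1)}$ preserves $Q$, maps $Q^m$ into $Q^{m-1}$, and induces
\begin{equation}\label{eq: symbol}
j_{(1)}:E_m\to E_{m-1}.
\end{equation}

By Lemma~\ref{lem: poles}(ii) and \eqref{eq: second bound}, there is an $h$ such that $Z^j_{h,D}(G)$ is finite-dimensional for every $D$. By Lemmas~\ref{lem: poles}(i) and~\ref{lem: semicontinuity}, $E\subset Z_{h,D}(G)$ for some $D$. So the kernel of $j_{(1)}$ on $E$ lies in $Z^j_{h,D}(G)$. It follows that \eqref{eq: symbol} is injective for all $m$ greater than some $m_0$.

Let $M_m$ be the finite-dimensional space of linear functionals on $Q$ that vanish on $Q^{m+1}$, and let $M=\bigcup_mM_m$. Precomposition with $L_0$ maps $M_{m-1}$ into $M_m$. On the quotients $M_m/M_{m-1}=E_m^*$ it induces the transpose of \eqref{eq: symbol}, which is surjective for $m>m_0$. Hence $M$ is generated by $M_{m_0}$ as a $\bbC[L_0]$-module. Its torsion submodule is therefore finite-dimensional.

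Now let $v\in Q$ be homogeneous of weight $N$. We claim that
\[
(-1)^N(\Theta v)_{(2N-1)}w=\ip{v,w}\,\Omega\qquad\text{for all }w\in Q.
\]
By \eqref{eq: adjoint}, the left-hand side is $(v_{(-1)})^*w$. The identity is clear when $w$ has weight at most $N$. When $w$ has larger weight, it holds because $w\perp v_{(-1)}V_+$. Applying $\varphi$, we obtain
\[
\ip{v,w}=(-1)^N\ip{\hO,\varphi(\Theta v)_{(2N-1)}\varphi(w)}.
\]
The right-hand side vanishes for $w\in Q^{2N+1}$, by considering weights. So the functional $\ip{v,\cdot\,}$ belongs to $M$, and it is killed by $L_0-N$. Thus $v\mapsto\ip{v,\cdot\,}$ is an antilinear injection of $Q$ into the torsion submodule of $M$, and $Q$ is finite-dimensional.
\end{proof}

\begin{thm}\label{thm: generation}
Every unitary VOA of central charge $c<2$ is strongly finitely generated.
\end{thm}

\begin{proof}
If $V$ is $C_2$-cofinite, there is nothing to prove. Otherwise, a residual algebra $B$ has central charge less than $1$. By \cite{FQS}, $B$ is either $\bbC$ or a direct sum of irreducible modules over a unitary Virasoro minimal model. The sum is finite, because there are finitely many such modules and the weight spaces of $B$ are finite-dimensional. Each of these modules is $C_2$-cofinite \cite[Prop.~5.2]{ABD}, hence so is $B$. Proposition~\ref{prop: criterion} applies.
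\end{proof}

\begin{rem}\label{rem: limit}
The hypothesis $c<2$ is used only to show that $B$ is $C_2$-cofinite. For larger $c$, our argument shows that the kernel of \eqref{eq: symbol} has polynomial growth, but not that it is finite-dimensional. The module $M$ is then not known to be finitely generated.
\end{rem}

\begin{thebibliography}{FKRW95}

\bibitem[ABD04]{ABD}
T.~Abe, G.~Buhl, and C.~Dong.
Rationality, regularity, and $C_2$-cofiniteness.
{\em Trans. Amer. Math. Soc.}, 356:3391--3402, 2004.

\bibitem[Ara12]{Arakawa}
T.~Arakawa.
A remark on the $C_2$-cofiniteness condition on vertex algebras.
{\em Math. Z.}, 270:559--575, 2012.

\bibitem[BMR19]{BMR}
C.~Beem, C.~Meneghelli, and L.~Rastelli.
Free field realizations from the Higgs branch.
{\em J. High Energy Phys.}, 09:058, 2019.

\bibitem[BR87]{BR}
O.~Bratteli and D.~W. Robinson.
{\em Operator algebras and quantum statistical mechanics 1}.
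Springer, second edition, 1987.

\bibitem[BSM90]{BSM}
D.~Buchholz and H.~Schulz-Mirbach.
Haag duality in conformal quantum field theory.
{\em Rev. Math. Phys.}, 2:105--125, 1990.

\bibitem[Car04]{Carpi}
S.~Carpi.
On the representation theory of Virasoro nets.
{\em Comm. Math. Phys.}, 244:261--284, 2004.

\bibitem[CKLW18]{CKLW}
S.~Carpi, Y.~Kawahigashi, R.~Longo, and M.~Weiner.
From vertex operator algebras to conformal nets and back.
{\em Mem. Amer. Math. Soc.}, 254(1213), 2018.

\bibitem[CL19]{CL}
T.~Creutzig and A.~R. Linshaw.
Cosets of affine vertex algebras inside larger structures.
{\em J. Algebra}, 517:396--438, 2019.

\bibitem[DZ08]{DZ}
C.~Dong and W.~Zhang.
Rational vertex operator algebras are finitely generated.
arXiv:0806.2346, 2008.

\bibitem[Eq26]{RC}
{\em The equivalence of rationality and $C_2$-cofiniteness for unitary vertex operator algebras}.
Preprint, arXiv:2612.44915.

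\bibitem[FH05]{FH}
C.~J. Fewster and S.~Hollands.
Quantum energy inequalities in two-dimensional conformal field theory.
{\em Rev. Math. Phys.}, 17:577--612, 2005.

\bibitem[FJ96]{FJ}
K.~Fredenhagen and M.~J\"or\ss.
Conformal Haag--Kastler nets, pointlike localized fields and the existence of operator product expansions.
{\em Comm. Math. Phys.}, 176:541--554, 1996.

\bibitem[FKRW95]{FKRW}
E.~Frenkel, V.~Kac, A.~Radul, and W.~Wang.
$\mathcal W_{1+\infty}$ and $\mathcal W(\mathfrak{gl}_N)$ with central charge $N$.
{\em Comm. Math. Phys.}, 170:337--357, 1995.

\bibitem[FQS86]{FQS}
D.~Friedan, Z.~Qiu, and S.~Shenker.
Details of the non-unitarity proof for highest weight representations of the Virasoro algebra.
{\em Comm. Math. Phys.}, 107:535--542, 1986.

\bibitem[FST89]{FST}
P.~Furlan, G.~M. Sotkov, and I.~T. Todorov.
Two-dimensional conformal quantum field theory.
{\em Riv. Nuovo Cimento}, 12(6):1--202, 1989.

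\bibitem[GN03]{GN}
M.~R. Gaberdiel and A.~Neitzke.
Rationality, quasirationality and finite $W$-algebras.
{\em Comm. Math. Phys.}, 238:305--331, 2003.

\bibitem[GR26]{GR}
T.~Gannon and B.~C. Rayhaun.
Classification of rational $c=1$ vertex operator algebras and vertex operator superalgebras.
arXiv:2609.00122, 2026.

\bibitem[GW85]{GW}
R.~Goodman and N.~R. Wallach.
Projective unitary positive-energy representations of $\mathrm{Diff}(S^1)$.
{\em J. Funct. Anal.}, 63:299--321, 1985.

\bibitem[GLW98]{GLW}
D.~Guido, R.~Longo, and H.-W. Wiesbrock.
Extensions of conformal nets and superselection structures.
{\em Comm. Math. Phys.}, 192:217--244, 1998.

\bibitem[HT25a]{HTa}
A.~G. Henriques and J.~E. Tener.
Every conformal net has an associated unitary VOA.
arXiv:2507.20735, 2025.

\bibitem[HT25b]{HTb}
A.~G. Henriques and J.~E. Tener.
Integrating positive energy representations of the Virasoro algebra.
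arXiv:2506.08684, 2025.

\bibitem[HT26a]{HTc}
A.~G. Henriques and J.~E. Tener.
A genus zero functorial CFT associated to the vacuum sector of a conformal net.
arXiv:2608.24437, 2026.

\bibitem[HT26b]{HTd}
A.~G. Henriques and J.~E. Tener.
Integrable VOAs.
arXiv:2612.14770, 2026.

\bibitem[KL04]{KL}
Y.~Kawahigashi and R.~Longo.
Classification of local conformal nets. Case $c<1$.
{\em Ann. of Math. (2)}, 160:493--522, 2004.

\bibitem[LL21]{LL}
B.~H. Lian and A.~R. Linshaw.
Vertex algebras and commutative algebras.
arXiv:2107.03243, 2021.

\bibitem[RS75]{RS}
M.~Reed and B.~Simon.
{\em Methods of modern mathematical physics II: Fourier analysis, self-adjointness}.
Academic Press, 1975.

\bibitem[Tan18]{Tanimoto}
Y.~Tanimoto.
Ground state representations of some non-rational conformal nets.
arXiv:1807.11723, 2018.

\bibitem[WY26]{WY}
H.~Wang and J.~Yang.
Strong locality and sharp insertion radii for unitary vertex operator algebras.
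arXiv:2612.34460, 2026.

\bibitem[Xu05]{Xu}
F.~Xu.
Strong additivity and conformal nets.
{\em Pacific J. Math.}, 221:167--199, 2005.

\bibitem[Zhu96]{Zhu}
Y.~Zhu.
Modular invariance of characters of vertex operator algebras.
{\em J. Amer. Math. Soc.}, 9:237--302, 1996.

\end{thebibliography}

\end{document}
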